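\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\bt}{\boxtimes}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\FP}{\operatorname{FP}}

\title{\bf Rigidity of vertex tensor categories\\ without $C_2$-cofiniteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a simple vertex operator algebra $V$ with two properties: (i) $V$ has no negative weights, $V_{(0)}=\C\mathbf 1$ and $V'\cong V$. (ii) There are only finitely many inequivalent irreducible $C_1$-cofinite $V$-modules. Neither complete reducibility nor $C_2$-cofiniteness is assumed. We prove that $C_1$-cofinite $V$-modules have finite length, that their submodules and contragredients are again $C_1$-cofinite, and that their braided tensor category is rigid and ribbon. Condition (ii) holds for all quasi-lisse and all rational vertex operator algebras. We also prove that the conformal weights of these modules are rational numbers.
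\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper proves the rigidity of the braided tensor category of $C_1$-cofinite modules for a simple self-contragredient vertex operator algebra, assuming only that this category has finitely many irreducible objects.

Huang \cite{H2} proved that the modules for a simple vertex operator algebra $V$ form a modular tensor category when $V$ satisfies Condition (i) of the abstract, is rational and is $C_2$-cofinite. His proof of the rigidity rests on the Verlinde formula. Etingof and Penneys \cite{EP} later found a categorical argument, based on linear relations among braidings. Extending it, McRae \cite{McR} has recently removed the rationality hypothesis; he attributes the main argument to ChatGPT, prompted by B.~Gui.

It remains to understand what happens without $C_2$-cofiniteness. The main class of interest is that of the quasi-lisse vertex operator algebras of Arakawa and Kawasetsu \cite{AK}, whose associated varieties have finitely many symplectic leaves. It contains the simple affine vertex operator algebras at admissible levels and their $W$-algebras \cite{A}, and conjecturally all the vertex algebras coming from four-dimensional $\mathcal N=2$ superconformal field theories \cite{BR}. Rigidity has been established in particular families, beginning with \cite{CHY}. We know of no general theorem for this class.

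For any $V$, Huang \cite{H3} has constructed a braided monoidal structure on the category $\CC$ of $C_1$-cofinite $V$-modules. McRae \cite{McR} proves that $\CC$ is rigid when $V$ is simple and self-contragredient \emph{and $\CC$ is closed under contragredients}. The last hypothesis is the difficulty. It is automatic for $C_2$-cofinite $V$. In general, $C_1$-cofiniteness of $W$ gives no evident null vectors in $W'$. So the candidate for the dual of $W$ is not known to be in the category, and $\CC$ is not known to be abelian.

We show that finiteness of the set of irreducible objects forces the duals to exist.

\begin{thm}\label{main}
Let $V$ be a simple vertex operator algebra satisfying Conditions (i) and (ii). Then every $C_1$-cofinite $V$-module has finite length, and its submodules and its contragredient are $C_1$-cofinite. The category $\CC$ is an abelian ribbon category, with duals given by contragredient modules.
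\end{thm}

The theorem applies to every quasi-lisse $V$ that is simple and satisfies (i). It also applies to every rational such $V$, so the rigidity theorem of \cite{H2} holds for $C_1$-cofinite modules without the $C_2$-cofiniteness hypothesis. We actually prove a local version, Theorem \ref{local}, in which $V$ need only satisfy (i).

The model for the proof is the fact that a finite cancellative monoid is a group. The role of cancellation is played by a descent theorem, Theorem \ref{descent}, which manufactures module maps into $V$. It is proved using correlation functions in which the modules at $0$ and $\infty$ need not be $C_1$-cofinite. The differential equations for these functions are obtained by a variant of Huang's method \cite{H1}. The idea of extracting duality from a linear dependence among braidings is due to Etingof and Penneys. Their argument and McRae's start from a candidate dual inside the category. Here the dependence is used to produce that candidate, and McRae's theorem is applied only at the last step.

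Three things are not proved here. We do not know whether $\CC$ is always rigid when Condition (ii) fails. We do not show that a rational vertex operator algebra is $C_2$-cofinite, or that all its irreducible modules are $C_1$-cofinite. Finally, there is no modularity statement: the braiding can be degenerate already for $\widehat{\mathfrak{sl}}_2$ at admissible levels \cite{CHY}.

Section 1 collects the results on tensor products that we use. Section 2 studies products of intertwining operators and proves the descent theorem. Section 3 constructs the relations among braidings. Section 4 contains the proof of the rigidity, and Section 5 gives the applications.

\section{Review of the tensor product theory}

Throughout, $V$ is simple and satisfies Condition (i). A \emph{module} is a generalized $V$-module $W=\coprod W_{[n]}$ such that the generalized weight spaces are finite-dimensional, the weights lie in finitely many sets $h+\N$, and some power of the nilpotent part of $L(0)$ vanishes. Subquotients and contragredients of modules are modules. The \emph{depth} $d(w)\in\N$ of a homogeneous vector is its weight minus the lowest weight of $W$ in the same class modulo $\mathbb Z$.

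Let $C_1(W)$ be the span of the vectors $u_{-1}w$ with $\wt u>0$, and put $Q(W)=W/C_1(W)$. The category $\CC$ consists of the modules with $\dim Q(W)<\infty$. These are precisely the $C_1$-cofinite grading-restricted generalized modules. They are finitely generated, so each nonzero one has an irreducible quotient. The category $\CC$ is closed under quotients and extensions.

Intertwining operators may be logarithmic \cite{HLZ}. We write $I(A;W_1,W_2)$ for the space of those of type $\binom{W_2}{A\,W_1}$. The \emph{image} of such an operator $\psi$ is the submodule spanned by the coefficients of all $\psi(a,z)w$. For module maps $h:B\to A$ and $g:W_2\to W_3$, the operators $\psi\cdot h$ and $g\psi$ are defined by composition. At positive real $z$ we always use the real logarithm.

We use the following results.

\begin{description}
\item[(T1)] (\cite{H3}) The category $\CC$ is braided monoidal, with a right exact tensor product $\bt$, unit $V$, braiding $c$ and twist $\theta=e^{2\pi iL(0)}$. There are universal intertwining operators $\Y_{A,B}\in I(A;B,A\bt B)$, with image $A\bt B$. The associativity isomorphism identifies
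\[
\Y_{A,B\bt C}(a,z_1)\Y_{B,C}(b,z_2)w\quad\text{with}\quad
\Y_{A\bt B,C}(\Y_{A,B}(a,z_1-z_2)b,z_2)w
\]
when $z_1>z_2>z_1-z_2>0$. The right unit isomorphism identifies $\Y_{A,V}(a,z)v$ with $e^{zL(-1)}Y_A(v,-z)a$.

\item[(T2)] (\cite{Mi}; see also \cite[Lemma 4.3]{McR}) Let $A,B\in\CC$, and let $M$ be a generalized module with weights in finitely many sets $h+\N$. The image of an intertwining operator of type $\binom{M}{A\,B}$ is in $\CC$. Hence the operator factors through $\Y_{A,B}$. Moreover,
\[
\dim Q(A\bt B)\le\dim Q(A)\,\dim Q(B).
\]

\item[(T3)] (\cite{FHL}, \cite{HLZ}) Since $V'\cong V$, the symmetries of intertwining operators give $I(A;W,V)\cong\Hom(W,A')$. For $A\ne0$, the identity of $A'$ gives a nonzero operator $\ev\in I(A;A',V)$. Its image is $V$, because $V$ is simple.

\item[(T4)] (\cite[Corollary 1.2]{McR}) A locally finite abelian pivotal braided r-category with simple unit and finitely many simple objects is rigid. As explained there, this applies to any monoidal subcategory of $\CC$ that consists of modules of finite length, has finitely many irreducible objects, and is closed under direct sums, subquotients and contragredients. The duals are the contragredients.
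\end{description}

We suppress associativity and unit isomorphisms. For objects we write $AB$ for $A\bt B$ and $X^k$ for $X^{\bt k}$. Juxtaposition of morphisms means composition.

\section{Products of intertwining operators and the descent theorem}

Fix $X_1,\dots,X_k\in\CC$ and arbitrary modules $W$ and $\tilde W$. Put $R=\C[z_i^{\pm1},(z_i-z_j)^{-1}]$. Let $u\in V$ and $g\in R[t^{\pm1},(t-z_i)^{-1}]$. If $g=\sum g_n(t-\zeta)^n$ at $\zeta\in\{0,z_1,\dots,z_k\}$, put $u_g^\zeta=\sum g_nu_n$. Define $u_g^\infty$ on $\tilde W'$ as the transpose of the corresponding sum for the expansion of $g$ in powers of $t$ at $\infty$.

A \emph{block} is a multilinear map $\Phi(w',x_1,\dots,x_k,w)$, with values in a differential $R$-algebra of functions or formal series, such that $\partial_{z_i}\Phi=\Phi(\dots,L(-1)x_i,\dots)$ and
\begin{equation}\label{ward}
\Phi(u_g^\infty w',\dots)=\sum_i\Phi(\dots,u_g^{z_i}x_i,\dots)+\Phi(\dots,u_g^0w).
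\end{equation}
All sums here are finite, so blocks remain blocks under analytic continuation and series expansion. By the Jacobi identity, the matrix elements of products and iterates of intertwining operators are blocks.

Choose finite-dimensional graded subspaces $F_i$ with $X_i=F_i+C_1(X_i)$.

\begin{lemma}\label{ode}
Let $\Phi$ be a block and $n\in\N$. The $R$-span of the values of $\Phi$ with $d(w),d(w')\le n$ is finitely generated and is stable under the $\partial_{z_i}$. The resulting connection has regular singularities.

Suppose $k=2$ and put $z_0=z_1-z_2$. Let $\Lambda$ be the column of the values $z_0^{d(x_1)+d(x_2)}\Phi(w',x_1,x_2,w)$, where $x_i$ runs through a homogeneous basis of $F_i$ and $w,w'$ through homogeneous bases in depth at most $n$. At fixed $z_2$,
\begin{equation}\label{indicial}
z_0\partial_{z_0}\Lambda=(B_0\otimes1+O(z_0))\Lambda ,
\end{equation}
where $B_0$ is a constant matrix of size $\dim F_1\otimes F_2$ that does not depend on $n$.
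\end{lemma}

\begin{proof}
Let $h=\wt u\ge1$ and take $g=t^{h-1}/(t-z_l)$ in (\ref{ward}). Displaying only the arguments acted on by $u$, we get
\begin{align}\label{red}
\Phi(u_{-1}x_l)={}&\sum_{i\ge0}a_i\Phi(u_ix_l)+\sum_{m\ne l}\sum_{i\ge0}b_{m,i}\Phi(u_ix_m)\nonumber\\
&+\sum_{j\ge0}z_l^{-h-j}\Phi(u_{h-1+j}w)+\sum_{j\ge0}z_l^{j+1-h}\Phi(u_{h-2-j}^{T}w').
\end{align}
Here $a_i\in\C z_l^{-1-i}$, $b_{m,i}=-z_l^{1-h}g^{(i)}(z_m)/i!$, and $T$ denotes the transpose.

The total depth $d=\sum_m d(x_m)$ drops by $i+1$ in the first two sums and by $h$ in the last two. In the third sum $d(w)$ drops by $j$, and in the fourth $d(w')$ drops by $j+1$. Induction on $d$ proves that the span is generated by the values with $x_i\in F_i$. Stability under $\partial_{z_i}$ is clear.

By \cite[II.4]{D}, it suffices to check regularity at the generic points of the boundary divisors in $(\mathbb P^1)^k$. For the divisors $z_p=z_q$, $z_p=0$ and $z_p=\infty$, multiply each value of $\Phi$ by
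\[
(z_p-z_q)^{d},\qquad z_p^{\,d(x_p)+d(w)},\qquad z_p^{\,d(x_p)-d(w')},
\]
respectively. The function $b_{m,i}$ has a pole of order at most $i+1$ on $z_l=z_m$. The function $z_l^hb_{m,i}$ is bounded as $z_l\to0,\infty$, and $z_m^{i+1-h}b_{m,i}$ is bounded as $z_m\to0,\infty$. It follows that in each case all coefficients of (\ref{red}), rewritten for the normalized values, are regular along the divisor.

The normalized values therefore span a finitely generated module over the local ring of the divisor. Since $L(-1)$ raises depth by one, this module is stable under $(z_p-z_q)\partial_{z_p}$ in the first case and under $z_p\partial_{z_p}$ in the other two. This proves regularity.

For $k=2$, reduce the normalized form of (\ref{red}) modulo $z_0$. Only the leading poles of the $b_{m,i}$ survive. Their coefficients are constants, and these terms do not alter $w$ or $w'$. This gives (\ref{indicial}).
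\end{proof}

Near a divisor with normal crossings, the solutions of a regular connection are finite sums of convergent power series multiplied by complex powers and logarithms of the coordinates. Every formal solution of this shape converges \cite{D}. Products and iterates have this shape in the usual ratios of the $z_i$ and their differences. So they converge absolutely in the usual regions, and their expansions are unique.

\begin{prop}\label{star}
Let $A,B\in\CC$, $\phi\in I(A;W_2,W_3)$ and $\psi\in I(B;W_1,W_2)$, where the $W_i$ are arbitrary modules. There is a unique $\phi*\psi\in I(AB;W_1,W_3)$ such that
\[
\langle w',\phi(a,z_1)\psi(b,z_2)w\rangle=
\langle w',(\phi*\psi)(\Y_{A,B}(a,z_1-z_2)b,z_2)w\rangle
\]
for $z_1>z_2>z_1-z_2>0$. It is zero if and only if $\phi(a,z)$ annihilates the image of $\psi$ for all $a$.
\end{prop}

\begin{proof}
Expand the left-hand side at $z_0=z_1-z_2=0$ as
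\[
G=\sum_{s,i}\langle w',E_{s,i}(a,b;z_2)w\rangle\,z_0^s(\log z_0)^i .
\]
By Lemma \ref{ode}, $s+d(a)+d(b)$ lies in $\operatorname{Spec}B_0+\N$, and $i$ is less than the size of $B_0$. These bounds do not depend on $w$ or $w'$.

Take $a$ and $b$ homogeneous. Identity (\ref{ward}) with $u=\omega$ and $g=t$ shows that $G$ is homogeneous up to logarithms. Hence each $E=E_{s,i}(a,b;z_2)$ is a finite sum of fields from $W_1$ to $W_3$, multiplied by functions $z_2^r(\log z_2)^j$.

Each $E$ is local with respect to every $Y(u,t)$. To see this, take $g=t^m(t-z_2)^n$ in (\ref{ward}). For large $n$ the term at $z_2$ vanishes. The term at $z_1$ is a finite sum of series $G(u_ja,b)$ with coefficients divisible by $z_0^{n-j}$. By the uniform lower bound on exponents, it does not contribute to $z_0^s$ once $n$ exceeds a number independent of $m$, $w$ and $w'$. Thus $(t-z_2)^n[Y(u,t),E]=0$.

Regard the component fields of the operators $E$ as fields on $W_1\oplus W_3$ that vanish on $W_3$. Together with the $Y(u,t)$ they form a local set. By Li's theorem on local systems \cite{L}, the operators $E$ generate a weak $V$-module under
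\[
u_nE=\operatorname{Res}_t\big((t-z_2)^nY(u,t)E-(-z_2+t)^nE\,Y(u,t)\big),
\]
and evaluation on $W_1$ satisfies the Jacobi identity. This action commutes with multiplication by functions of $z_2$, so the factors $z_2^r(\log z_2)^j$ cause no difficulty.

Now take $g=(t-z_2)^m(t-z_1)^n$ in (\ref{ward}) and expand in $z_0$. The result is the Jacobi identity for
\[
\Y(a,z_0)b=\sum_{s,i} E_{s,i}(a,b;z_2)\,z_0^s(\log z_0)^i .
\]
Also $\partial_{z_0}\Y(a,z_0)=\Y(L(-1)a,z_0)$. Hence the span $M$ of the operators $E$ is a submodule, and $E_{s,i}(a,b;z_2)$ has generalized weight $\wt a+\wt b+s$. These weights lie in finitely many sets $h+\N$. By (T2), $\Y$ factors through a module map $AB\to M$.

Finally, (\ref{ward}) with $u=\omega$ and $g=1$ gives $L(-1)E=\partial_{z_2}E$. So evaluation is an element of $I(M;W_1,W_3)$. Its pullback to $AB$ is the required operator $\phi*\psi$. Uniqueness and the last assertion follow from the uniqueness of the expansions at $z_0=0$ and at $z_2=0$.
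\end{proof}

\begin{prop}\label{assoc}
Let $\phi,\psi,\chi$ be composable intertwining operators whose first arguments lie in $A,B,C\in\CC$. Then $\phi*(\psi*\chi)=(\phi*\psi)*\chi$.
\end{prop}

\begin{proof}
We argue as for the pentagon axiom in \cite[Section 1]{H2}. Put $z_{ij}=z_i-z_j$ and work near $(z_1,z_2,z_3)=(7,6,4)$. Consider the matrix elements of
\begin{gather*}
\phi(a,z_1)\psi(b,z_2)\chi(x,z_3),\\
\phi(a,z_1)\,(\psi*\chi)(\Y(b,z_{23})x,z_3),\\
(\phi*(\psi*\chi))(\Y(a,z_{13})\Y(b,z_{23})x,z_3),\\
(\phi*\psi)(\Y(a,z_{12})b,z_2)\,\chi(x,z_3),\\
((\phi*\psi)*\chi)(\Y(\Y(a,z_{12})b,z_{23})x,z_3),
\end{gather*}
where each $\Y$ is the appropriate universal operator. By Lemma \ref{ode} with $k=3$, all five converge absolutely near this point. So does the series obtained from the third by rewriting its inner product as an iterate, using (T1).

Proposition \ref{star}, applied term by term, shows that the first series equals the second and the third, and also the fourth and the fifth. Thus the two operators in the statement give the same function when evaluated on $\Y(\Y(a,z_{12})b,z_{23})x$. The coefficients of these iterates span $ABC$.
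\end{proof}

For $M,B,C\in\CC$ and $\psi\in I(B;W,C)$, define
\[
M\bt\psi=\Y_{M,C}*\psi\in I(MB;W,MC).
\]
Uniqueness in Proposition \ref{star} gives, for morphisms $g:M\to M_1$ and $h:B_1\to B$,
\begin{equation}\label{nat}
(M_1\bt\psi)\cdot(g\bt h)=(g\bt1_C)\big(M\bt(\psi\cdot h)\big).
\end{equation}
Proposition \ref{assoc} and (T1) give
\begin{equation}\label{tens}
(M_1M_2)\bt\psi=M_1\bt(M_2\bt\psi).
\end{equation}

\begin{lemma}\label{onto}
If $e\in I(B;W,V)$ is nonzero, then $M\bt e$ has image $M$. In particular, the tensor product of two nonzero objects of $\CC$ is nonzero.
\end{lemma}

\begin{proof}
Let $\rho$ be the quotient of $M$ by the image of $M\bt e$. Then $(\rho\Y_{M,V})*e=0$. The image of $e$ is $V$, so $\rho\Y_{M,V}(m,z)\mathbf 1=0$ for all $m$. Hence $\rho=0$. For the last assertion take $e=\ev\in I(B;B',V)$.
\end{proof}

\begin{thm}[Descent]\label{descent}
Let $A,P,S\in\CC$, with $S$ irreducible, and let $\gamma:P\to S$ be nonzero. Suppose $T:AP\to S$ and $\tilde T:PA\to S$ satisfy
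\[
\tilde T\bt\gamma=\gamma\bt T:\ PAP\longrightarrow SS .
\]
Then there is a module map $\varphi:A\to V$ such that $\tilde T=\gamma\bt\varphi$.
\end{thm}

\begin{proof}
Let $\ev\in I(S;S',V)$. The module $S'$ need not be in $\CC$. Put
\[
\eta=A\bt(\ev\cdot\gamma)\in I(AP;S',A),\qquad \psi=\ev\cdot T\in I(AP;S',V).
\]
Pull back $S\bt\ev$ along both sides of the hypothesis. By (\ref{nat}) and (\ref{tens}),
\begin{equation}\label{two}
\tilde T\,(P\bt\eta)=\gamma\,(P\bt\psi).
\end{equation}
Define $\mathcal Z\in I(P;A\oplus V,S)$ by
\[
\mathcal Z(p,z)(a,v)=\tilde T\,\Y_{P,A}(p,z)a-\gamma\,\Y_{P,V}(p,z)v .
\]
Equation (\ref{two}) says that $\mathcal Z*(\eta,\psi)=0$. So $\mathcal Z(p,z)$ annihilates the image $\Gamma\subset A\oplus V$ of $(\eta,\psi)$.

If $\Gamma\cap V\ne0$, then $(0,\mathbf 1)\in\Gamma$. This gives $\gamma(e^{zL(-1)}p)=0$ for all $p$, which is false. By Lemma \ref{onto}, $\Gamma$ projects onto $A$. Hence $\Gamma$ is the graph of a module map $\varphi:A\to V$. The vanishing of $\mathcal Z$ on $\Gamma$ means that $\tilde T=\gamma\bt\varphi$.
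\end{proof}

\section{Linear relations among braidings}

In this section and the next, $\D$ is a full subcategory of $\CC$ that contains $V$ and is closed under direct sums, tensor products and quotients. We assume that the set $\Sc$ of equivalence classes of its irreducible objects is finite. Under Condition (ii) one can take $\D=\CC$.

Let $h_S$ be the lowest weight of $S\in\Sc$. For any module $N$, put
\[
\ell(N)=\sum_{S\in\Sc}\dim N_{[h_S]}.
\]
This number is finite, is additive on short exact sequences, and is positive on $\Sc$. For $M\in\D$, put $a(M)=\max_{S\in\Sc}\dim\Hom(M,S)$.

\begin{lemma}\label{bound}
For $M\in\D$ and any module $N$,
\[
\dim\Hom(M,N)\le\ell(N)\,a(M),\qquad a(M)\le\dim Q(M).
\]
\end{lemma}

\begin{proof}
A nonzero quotient of $M$ has a quotient in $\Sc$. So $\Hom(M,N)=0$ if $N$ has no subquotient in $\Sc$. Otherwise choose $N_2\subset N_1\subset N$ with $N_1/N_2\in\Sc$. Apply induction on $\ell$ to $N_2$ and $N/N_1$, and use the left exactness of $\Hom(M,-)$.

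For the second inequality, $n$ linearly independent maps $M\to S$ give a surjection $M\to S^{\oplus n}$, and $Q(S)\ne0$.
\end{proof}

For $X\in\CC$ and $1\le i\le k$, let
\[
d_i=c_{X^{i-1},X}\bt1_{X^{k-i}}\in\operatorname{Aut}(X^k).
\]
This morphism brings the $i$-th factor to the front, and $d_1$ is the identity.

\begin{prop}\label{relation}
Let $X\in\D$ be nonzero. There exist $k\ge3$, $S\in\Sc$ and morphisms $\gamma,\beta_2,\dots,\beta_k:X^{k-1}\to S$, with $\gamma\ne0$, such that
\begin{equation}\label{rel}
1_X\bt\gamma=\sum_{i=2}^k(1_X\bt\beta_i)\,d_i .
\end{equation}
The same is true for the reversed braiding.
\end{prop}

\begin{proof}
Put $a_k=a(X^k)$. By Lemmas \ref{onto} and \ref{bound} and by (T2),
\[
1\le a_k\le(\dim Q(X))^k.
\]
For each $k\geq 3$, choose $S\in\Sc$ with $\dim\Hom(X^{k-1},S)=a_{k-1}$. Consider the linear map
\[
\Hom(X^{k-1},S)^{\oplus k}\to\Hom(X^k,XS),\qquad(\gamma_i)\mapsto\sum_i(1_X\bt\gamma_i)d_i .
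\]
If it is injective, then $ka_{k-1}\le La_k$, where $L=\max_{S\in\Sc}\ell(XS)$. This cannot hold for every $k\ge3$, since $a_k$ would then grow faster than any exponential.

So for some $k\ge3$ there is a relation $\sum_i(1_X\bt\gamma_i)d_i=0$ with some $\gamma_i\ne0$. Let $j$ be the least such index, and compose the relation on the right with $d_j^{-1}$. For $i>j$, the morphism $d_j$ involves only the first $i-1$ factors. By naturality of the braiding, $d_id_j^{-1}=(1_X\bt b)d_i$ for an automorphism $b$ of $X^{k-1}$. This gives (\ref{rel}) with $\gamma=\gamma_j$.

The argument applies equally to the braiding $c_{B,A}^{-1}$.
\end{proof}

For $i\ge2$, the hexagon axiom gives $d_i=(c_{X,X}\bt1)(1_X\bt\alpha_i)$, where $\alpha_i=c_{X^{i-2},X}\bt1$. Put $P=X^{k-1}$ and $Y=(X^{k-2})^{\oplus(k-1)}$. Assemble the $\alpha_i$ into $\alpha:P\to XY$ and the $\beta_i$ into $\beta:XY\to S$. Then (\ref{rel}) reads
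\begin{equation}\label{cut}
1_X\bt\gamma=(1_X\bt\beta)(c_{X,X}\bt1_Y)(1_X\bt\alpha).
\end{equation}

If $X$ had a dual, this identity would express the partial trace of a morphism $f:AX\to X$, tensored with $\gamma$, without mention of the dual. The next lemma shows that the resulting expression satisfies the hypothesis of the descent theorem in any case.

\begin{lemma}\label{trace}
Assume (\ref{cut}). For $A\in\CC$ and $f:AX\to X$, put
\[
T=\beta\,(f\bt1_Y)(1_A\bt\alpha):AP\to S.
\]
Then $(Tc_{A,P}^{-1})\bt\gamma=\gamma\bt T$.
\end{lemma}

\begin{proof}
On a product of four factors, each $X$ or $Y$, let $\sigma_i$ denote the braiding of the factors in positions $i$ and $i+1$. By naturality, $1_{XY}\bt\gamma$ is equal to each of
\begin{gather*}
(1_X\bt c_{S,Y})(1_X\bt\gamma\bt1_Y)(1_X\bt c_{P,Y}^{-1}),\\
(1_X\bt c_{Y,S}^{-1})(1_X\bt\gamma\bt1_Y)(1_X\bt c_{Y,P}).
\end{gather*}
Substitute (\ref{cut}) in both, and move $\alpha$ and $\beta$ through the braidings. Since $\sigma_1$ and $\sigma_3$ commute, we obtain
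\begin{align*}
1_{XY}\bt\gamma&=(1_{XY}\bt\beta)\,\sigma_2\sigma_1\sigma_2^{-1}\,(1_{XY}\bt\alpha)\\
&=(1_{XY}\bt\beta)\,\sigma_2^{-1}\sigma_1\sigma_2\,(1_{XY}\bt\alpha).
\end{align*}

Write $\hat f=f\bt1_{YXY}$ and $\hat\alpha=1_A\bt\alpha\bt\alpha$. In $T\bt\gamma$, the morphism $\gamma$ may be applied either after $f$ or before it. Using the first formula in the first case and the second in the second, we get
\begin{equation}\label{both}
T\bt\gamma=(\beta\bt\beta)\,\sigma_2\sigma_1\sigma_2^{-1}\,\hat f\,\hat\alpha
=(\beta\bt\beta)\,\hat f\,\sigma_2^{-1}\sigma_1\sigma_2\,\hat\alpha .
\end{equation}
A braid standing to the right of $\hat f$ is understood to be tensored with $1_A$.

Let $\Sigma=c_{XY,XY}=\sigma_2\sigma_1\sigma_3\sigma_2$. The braid
\[
\sigma_2^{-1}\sigma_1\sigma_2\Sigma^{-1}=\sigma_2^{-1}\sigma_3^{-1}\sigma_2^{-1}
\]
does not involve the first factor, so it commutes with $\hat f$. Using the last expression in (\ref{both}) and then the middle one,
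\begin{align*}
c_{S,S}(T\bt\gamma)(1_A\bt c_{P,P}^{-1})
&=(\beta\bt\beta)\,\Sigma\,\sigma_2^{-1}\sigma_3^{-1}\sigma_2^{-1}\,\hat f\,\hat\alpha\\
&=(\beta\bt\beta)\,\sigma_2\sigma_1\sigma_2^{-1}\,\hat f\,\hat\alpha=T\bt\gamma .
\end{align*}
By naturality and the hexagon axiom, the left-hand side is also
\[
(\gamma\bt T)\,c_{AP,P}\,(1_A\bt c_{P,P}^{-1})=(\gamma\bt T)(c_{A,P}\bt1_P).
\]
The lemma follows.
\end{proof}

\section{The proof of the rigidity}

\begin{prop}\label{dual}
For every nonzero $Z\in\D$, there are $B\in\D$ and a surjection $ZB\to V$. In particular, $S'\in\D$ for every $S\in\Sc$.
\end{prop}

\begin{proof}
For nonzero $Z\in\D$, let $J(Z)\subset\Sc$ be the set of irreducible quotients of the modules $ZB$ with $B\in\D$. It is nonempty, and $J(Z_1Z_2)\subset J(Z_1)\cap J(Z_2)$. Choose $Z_0$ with $J(Z_0)$ minimal. By Lemma \ref{onto}, $Z_0Z\ne0$, so $J(Z_0)=J(Z_0Z)\subset J(Z)$ for every nonzero $Z$.

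Fix $X\in J(Z_0)$. Then $X$ is a quotient of some $ZB$ for every nonzero $Z\in\D$. It therefore suffices to prove the first assertion for $Z=X$.

Apply Proposition \ref{relation} to $X$ with the reversed braiding. We obtain the analogue of (\ref{cut}), with $c_{X,X}^{-1}$ in place of $c_{X,X}$, for certain objects $P_0,Y_0,S_0$. By the choice of $X$, there is a surjection $q:S_0B_0\to X$ with $B_0\in\D$. Tensor the relation with $1_{B_0}$ and compose it with $1_X\bt q$. With $P_-=P_0B_0$ and $A=Y_0B_0$, we get morphisms
\[
\alpha_-:P_-\to XA,\qquad\beta_-:XA\to X,\qquad\gamma_-:P_-\to X,
\]
where $\gamma_-$ is surjective, such that
\begin{equation}\label{neg}
1_X\bt\gamma_-=(1_X\bt\beta_-)(c_{X,X}^{-1}\bt1_A)(1_X\bt\alpha_-).
\end{equation}
Since $k\ge3$ in Proposition \ref{relation}, we have $A\cong XA_1$ for some $A_1\in\D$.

Next take a relation (\ref{cut}) for $X$ with the original braiding. Put $f=\beta_-c_{A,X}:AX\to X$, and let $T$ be as in Lemma \ref{trace}. We claim that $T\ne0$. By the hexagon axiom and naturality,
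\[
(1_X\bt c_{A,X})(\alpha_-\bt1_X)=(c_{X,X}^{-1}\bt1_A)(1_X\bt\alpha_-)\,c_{P_-,X}.
\]
So (\ref{neg}) gives
\[
(1_X\bt f)(\alpha_-\bt1_X)=(1_X\bt\gamma_-)\,c_{P_-,X}=c_{X,X}(\gamma_-\bt1_X).
\]
Combining this with (\ref{cut}), we find
\begin{align*}
(1_X\bt T)(\alpha_-\bt1_P)&=(1_X\bt\beta)(c_{X,X}\bt1_Y)(1_X\bt\alpha)(\gamma_-\bt1_P)\\
&=\gamma_-\bt\gamma .
\end{align*}
The last morphism maps onto $XS$, which is nonzero by Lemma \ref{onto}. This proves the claim.

By Lemma \ref{trace} and Theorem \ref{descent}, $Tc_{A,P}^{-1}=\gamma\bt\varphi$ for some $\varphi:A\to V$. Since $T\ne0$, the map $\varphi:XA_1\to V$ is nonzero, hence surjective.

Finally, let $S\in\Sc$. By (T3), a surjection $SB\to V$ gives a nonzero map $B\to S'$. As $S'$ is irreducible, it is a quotient of $B$.
\end{proof}

\begin{prop}\label{kernel}
Let $M\in\D$ and let $\pi:M\to X$ be a surjection with $X$ irreducible. Then $K=\ker\pi$ is in $\D$.
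\end{prop}

\begin{proof}
Take a relation (\ref{rel}) for $X$. Write $\bar\pi=\pi^{\bt(k-1)}$, and let $d_i^M$ be the analogue of $d_i$ on $M^k$. Define
\[
\Delta=1_M\bt\gamma\bar\pi-\sum_{i=2}^k(1_M\bt\beta_i\bar\pi)\,d_i^M:\ M^k\to MS .
\]
By naturality and (\ref{rel}), $(\pi\bt1_S)\Delta=0$. Each term with $i\ge2$ applies $\pi$ to the first factor of $M^k$, so it factors through $\pi\bt1_{M^{k-1}}$.

By Proposition \ref{dual}, $S'\in\D$, and $\ev$ is now a morphism $SS'\to V$ in $\D$. Let $N$ be the image of
\[
(1_M\bt\ev)(\Delta\bt1_{S'}):M^kS'\to M .
\]
Then $N\in\D$ and $N\subset K$.

Let $\rho:M\to M/N$ be the quotient map. Put $E=M^{k-1}S'$ and $e=\ev\,(\gamma\bar\pi\bt1_{S'}):E\to V$. The map $e$ is surjective. By the definition of $N$ and the observation above, $\rho\,(1_M\bt e)$ factors through $\pi\bt1_E$. Evaluating on $\Y_{M,E}(m,z)x$, we obtain
\[
\rho\big(e^{zL(-1)}Y_M(e(x),-z)m\big)=0\qquad(m\in K,\ x\in E).
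\]
Choose $x$ with $e(x)=\mathbf 1$. Then $\rho(m)=0$ for all $m\in K$, so $K=N$.
\end{proof}

Let $\overline\D$ be the category of modules of finite length whose composition factors lie in $\Sc$.

\begin{thm}\label{local}
Let $V$ be a simple vertex operator algebra satisfying Condition (i). Let $\D\subset\CC$ be a full subcategory that contains $V$, is closed under direct sums, tensor products and quotients, and has finitely many irreducible objects. Then $\D\subset\overline\D\subset\CC$, and $\overline\D$ is an abelian ribbon category with duals given by contragredient modules.
\end{thm}

\begin{proof}
Let $M\in\D$ be nonzero. By Proposition \ref{kernel}, the kernel of a map from $M$ onto an irreducible module is in $\D$, and it has a smaller value of $\ell$. Induction on $\ell$ shows that $M\in\overline\D$.

Since $\CC$ is closed under extensions, $\overline\D\subset\CC$. The category $\overline\D$ is closed under subquotients by definition, and under contragredients by Proposition \ref{dual}. For $A,B\in\overline\D$, right exactness gives a finite filtration of $AB$ whose factors are quotients of modules $S_1S_2\in\D$, with $S_1,S_2\in\Sc$. So $\overline\D$ is closed under tensor products.

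By (T4), $\overline\D$ is rigid and its duals are the contragredients. The twist on $W'$ is the transpose of the twist on $W$, so $\overline\D$ is ribbon.
\end{proof}

Taking $\D=\CC$ proves Theorem \ref{main}. Taking for $\D$ the quotients of finite direct sums of tensor powers of one module gives the following.

\begin{cor}
Let $V$ be simple and satisfy Condition (i). Let $X$ be a $C_1$-cofinite module whose tensor powers have, altogether, only finitely many inequivalent irreducible quotients. Then $X$ has finite length, $X'$ is $C_1$-cofinite, and $X$ is rigid with dual $X'$.
\end{cor}

\begin{rema}{\rm
Proposition \ref{dual} is false for subcategories with infinitely many irreducible objects. For the rank one Heisenberg vertex operator algebra, the Fock modules with charges in $\N$ generate a subcategory closed under sums, tensor products and quotients, but not under contragredients.}
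\end{rema}

\section{Quasi-lisse and rational vertex operator algebras}

A quasi-lisse vertex operator algebra has finitely many irreducible ordinary modules \cite[Theorem 4.1]{AK}. The same is true of a rational one \cite{DLM}. Irreducible modules in our sense are ordinary, so Condition (ii) holds in both cases. Theorem \ref{main} therefore gives:

\begin{thm}
Let $V$ be a simple vertex operator algebra satisfying Condition (i).
\begin{enumerate}
\item If $V$ is quasi-lisse, then its $C_1$-cofinite modules form a locally finite abelian ribbon category with finitely many irreducible objects. In particular, the tensor product of such modules is exact.
\item If $V$ is rational, then its $C_1$-cofinite modules form a ribbon fusion category.
\end{enumerate}
\end{thm}

Rigidity also constrains the conformal weights. The argument is Etingof's proof of Vafa's theorem \cite{E}. We include it to make clear that it needs no projective objects.

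\begin{cor}
Under the hypotheses of Theorem \ref{main}, and in particular for quasi-lisse $V$, all weights of $C_1$-cofinite $V$-modules are rational.
\end{cor}

\begin{proof}
The Grothendieck ring of $\CC$ is a transitive $\mathbb Z_+$-ring of finite rank. It has a Frobenius--Perron dimension $\FP$, and its real span contains a positive element $\mathbf r$ with $[Y]\mathbf r=\FP(Y)\mathbf r$ for all $Y$.

Let $\lambda:\C\to\mathbb R$ be a $\mathbb Q$-linear map with $\lambda(1)=0$. It defines a homomorphism $\bar\lambda:\C^\times\to\mathbb R$ by $\bar\lambda(e^{2\pi ih})=\lambda(h)$. For an automorphism $f$ of $N\in\CC$, with generalized eigenmodules $N_\mu$, put
\[
\delta(f)=\sum_\mu\bar\lambda(\mu)\FP(N_\mu).
\]
Taking determinants on the multiplicity spaces of the layers of the socle filtration shows that $\delta(fg)=\delta(f)+\delta(g)$. By exactness of $\bt$, we have $\delta(f\bt1_Y)=\FP(Y)\delta(f)$.

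The number $\delta(\theta_N)$ is linear in $[N]$. So $m(N)=\delta(\theta_N)/\FP(N)$ makes sense for all positive elements of the real Grothendieck ring. For nonzero objects, the balancing axiom gives
\[
b(X,Y):=m(XY)-m(X)-m(Y)=\frac{\delta(c_{Y,X}c_{X,Y})}{\FP(X)\FP(Y)} .
\]
The hexagon axioms then give $b(X,YZ)=b(X,Y)+b(X,Z)$. After multiplication by $\FP(Z)$ this identity is linear in $[Z]$, so we may take $[Z]=\mathbf r$. We obtain $b=0$, and hence $m(X)=-b(X,\mathbf r)=0$.

For irreducible $X$ this says that $\lambda(h_X)=0$. Since $\lambda$ was arbitrary, $h_X$ is rational. Every object of $\CC$ has finite length, so the corollary follows.
\end{proof}

\end{document}
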